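\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CS}{\widehat{\C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\gl}{\mathfrak{g}}
\newcommand{\hl}{\mathfrak{h}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\arr}{\rightarrow}
\newcommand{\img}[1]{\mathop{\mathrm{IMG}}(#1)}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Rist}{Rist}
\DeclareMathOperator{\Aff}{Aff}

\title[Normal subgroups of iterated monodromy groups]{Normal subgroups
of the iterated monodromy group of a post-critically finite rational
function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
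\newtheorem{defi}{Definition}[section]

\begin{document}
\maketitle
\begin{abstract}
We prove that the iterated monodromy group of every post-critically
finite rational function with hyperbolic orbifold is weakly branch, and
that all its proper quotients are virtually nilpotent. We determine when
it is just-infinite and when it is branch.
\end{abstract}
\tableofcontents

\section{Introduction}

R.~Grigorchuk and A.~\.Zuk showed in~\cite{gz} that the group now known
as $\img{z^2-1}$ is weakly branch. It is not branch, and D.~Francoeur
proved that its proper quotients are virtually
nilpotent~\cite{francoeur}. The group $\img{z^2+i}$, on the other hand,
is branch~\cite{gss}.

Branching properties were established for the iterated monodromy groups
of quadratic polynomials by L.~Bartholdi and V.~Nekrashevych~\cite{bn},
and for several other functions, see for instance~\cite{bsz,hm}. These
results are obtained by computations with explicit wreath recursions.
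The general problem, to decide for which post-critically finite rational
functions the iterated monodromy group is branch or just-infinite, is
posed by N.~Matte Bon, V.~Nekrashevych, and T.~Zheng in~\cite{mnz}.

We solve this problem here. Power maps, Chebyshev polynomials, and
Latt\`es examples have virtually abelian iterated monodromy groups. Let
$f$ be any other post-critically finite rational function of degree at
least two. We show that $\img{f}$ is always weakly branch, and that its
quotient by any non-trivial normal subgroup is virtually nilpotent
(Theorem~\ref{th:weak}).

The rest depends on the superattracting periodic points of $f$ and of
its \emph{lifts}, which are certain rational functions semiconjugate to
iterates of $f$. The group is just-infinite if and only if no lift has
more than one superattracting periodic point (Theorem~\ref{th:ji}). It
is branch if and only if the inverse branches of the iterates of the
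lifts satisfy no multiplicative relation of a particular form
(Theorem~\ref{th:branch}). For example, if the Julia set of $f$ is the
whole sphere, or if $f$ is a polynomial whose Julia set is a dendrite,
then $\img{f}$ is a just-infinite branch group.

In the paper~\cite{nek:julia} of V.~Nekrashevych,
one-dimensional dynamical systems appear as slices of a
post-critically finite map of two variables. The geometry of this map is
deduced from the way it lifts loops in the complement of its
post-critical lines. We also pass to two variables, namely to the map
$f\times f$, whose iterated monodromy group is $\img{f}\times\img{f}$,
but we argue from the geometry to the group. The pairs of sections of
elements of $\img{f}$ at two given vertices are represented by loops on
a component of an iterated preimage of the diagonal. All but finitely
many of these curves have large genus. It then follows from a theorem of
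M.~Nori~\cite{nori} that the two sections are independent up to finite
index.

Several ideas are borrowed. G.~Levin's theorem on symmetries of Julia
sets~\cite{levin} was applied to curves in $\CS\times\CS$ in~\cite{gny}.
Lifts of rational functions were studied by F.~Pakovich~\cite{pakovich}.
Controlling a subdirect product by its projections to pairs of factors
is the method of~\cite{bhms}. Our use of Hodge theory for nilpotent
quotients is in the spirit of~\cite{campana}.

Two questions remain unanswered. We do not prove that the branch groups
that we find are \emph{regular} branch. The criterion for being branch
involves all iterates, and we give no bound on the number of iterates
that have to be inspected.

\subsection{Overview of the paper}

Section~\ref{s:function} introduces the functions, their lifts, and the
multiplicative relations. Section~\ref{s:techniques} fixes notation for
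iterated monodromy groups and states the known results that we need.

The preimages of the diagonal are studied in Section~\ref{s:diagonal}.
Its only result used later is Theorem~\ref{th:pairs} on pairs of
sections. In Section~\ref{s:rist} we deduce from it that the group is
weakly branch and has virtually nilpotent proper quotients.

After that, everything is decided by the homomorphisms from subgroups of
finite index to $\C$. We show in Section~\ref{s:characters} that all of
them are sums of winding numbers around superattracting periodic points.
The two criteria are proved in Section~\ref{s:criteria}. The last
section contains corollaries and examples.

\section{The rational function}
\label{s:function}

Let $f:\CS\arr\CS$ be a rational function of degree $d\ge 2$. Denote by
$J$ its Julia set, and by $P$ the union of the forward orbits of its
critical values. We assume that $P$ is finite. Denote by
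$P_\infty=P_\infty(f)\subseteq P$ the set of superattracting periodic
points. The local degrees of the iterates of $f$ at the preimages of a
point $p\notin P_\infty$ are bounded, since a backward orbit of $p$
passes through each critical point at most once.

We call $f$ \emph{exceptional} if its orbifold is parabolic. This means
that $f$ is conjugate to $z^{\pm d}$, to a Chebyshev polynomial up to
sign, or to a Latt\`es example. Equivalently, $f$ or an iterate of $f$
is a finite quotient of an affine map of a cylinder or a torus,
see~\cite{milnor:lattes}. \emph{Throughout the paper $f$ is not
exceptional.} In particular, $|P|\ge 3$.

Let us say that a round disc is \emph{small} if it is disjoint from
$P_\infty$ and contains at most one point of $P$.

\begin{lemma}
\label{l:small}
Let $\gamma$ be a smooth path in $\CS\setminus P$. For all large $n$,
every lift of $\gamma$ by $f^n$ is contained in a small disc.
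\end{lemma}

\begin{proof}
The lifts approach $J$ uniformly, and $J$ is disjoint from $P_\infty$.
Their diameters tend to zero uniformly, since $f$ expands an orbifold
metric on a neighborhood of $J$, see~\cite[\S 19]{milnor}.
\end{proof}

\begin{defi}
A \emph{lift} of $f^k$, where $k\ge 1$, is a pair $(F,\theta)$ of
non-constant rational functions such that $\theta\circ F=f^k\circ\theta$
and the map $y\mapsto(\theta(y),F(y))$ is injective outside a finite
set. We also say simply that $F$ is a \emph{lift}.
\end{defi}

The function $f$ itself is a lift, with $\theta$ equal to the identity.

\begin{lemma}
\label{l:lifts}
Let $(F,\theta)$ be a lift of $f^k$.
\begin{itemize}
\item[(i)] The critical values of $\theta$ belong to $P$.
\item[(ii)] If $t=\theta(y)\notin P$, then $\theta$ maps $F^{-n}(y)$
bijectively onto $f^{-kn}(t)$.
\item[(iii)] $P_\infty(F)=\theta^{-1}(P_\infty)$.
\end{itemize}
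\end{lemma}

\begin{proof}
The image of $(\theta,F)$ is a component of the curve $f^k(x)=\theta(y)$.
It has degree $\deg\theta$ over the $x$-axis, hence it is the whole
curve. In other words, the branched covering $\theta$ is isomorphic to
its pull-back by $f^k$, and so to its pull-back by $f^{kn}$. A critical
value $q\notin P$ of $\theta$ would therefore give $d^{kn}$ critical
values for every $n$. This proves (i), and (ii) follows from the
description of $\theta$ as a pull-back.

The same description shows that $F$ maps $\theta^{-1}(p)$ onto
$\theta^{-1}(f^k(p))$ for every $p$. Since $f^k$ permutes $P_\infty$,
the function $F$ permutes $\theta^{-1}(P_\infty)$. Finally, if
$F^n(a)=a$, then the local degree of $F^n$ at $a$ equals the local degree
of $f^{kn}$ at $\theta(a)$. This proves (iii).
\end{proof}

\begin{defi}
A \emph{unit} of a lift $F$ is a non-zero rational function whose zeros
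and poles belong to $P_\infty(F)$. We say that $F$ has a
\emph{multiplicative relation} if for some $n\ge 1$ there are units
$u_1,\ldots,u_N$, not all constant, such that
\[u_1(y_1(y))\,u_2(y_2(y))\cdots u_N(y_N(y))\equiv 1,\]
where $y_1(y),\ldots,y_N(y)$ are all the branches of $F^{-n}$ near a
generic point.
\end{defi}

\section{Techniques}
\label{s:techniques}

\subsection{Iterated monodromy groups}

Our general reference is~\cite{nek:book}. It will be convenient not to
identify the groups defined at different base-points.

For $t\notin P$ put $\Pi_t=\pi_1(\CS\setminus P,t)$. This group acts by
monodromy on the rooted tree $T_t=\bigsqcup_{n\ge 0}f^{-n}(t)$,
transitively on each level. Let $K_t$ be the kernel of the action. The
\emph{iterated monodromy group} is $G_t=\Pi_t/K_t$. Its isomorphism
class $\img{f}$ does not depend on $t$, and we write $G=G_t$ when $t$ is
fixed. The image in $G_t$ of a subgroup $\Lambda\le\Pi_t$ is denoted
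$\ov\Lambda$.

We denote by $\St(v)$ the stabilizer of a vertex $v$, and by $\St(n)$
the pointwise stabilizer of the $n$th level, in $\Pi_t$ or in $G_t$. The
subtree growing from $v\in f^{-n}(t)$ is $T_v$. Lifting loops by $f^n$
defines an epimorphism
\[\phi_v:\St(v)\cong\pi_1(\CS\setminus f^{-n}(P),v)\arr\Pi_v.\]
It induces an epimorphism from $\St(v)\le G_t$ onto $G_v$, also denoted
$\phi_v$, which is restriction to $T_v$. The element $\phi_v(g)$ is the
\emph{section} of $g$ at $v$.

An element of $\Pi_t$ is \emph{peripheral} if it is conjugate to a power
of a small loop around a point $p\in P$. If $p\notin P_\infty$, then it
has finite order in $G_t$.

\subsection{Branch groups and solvable groups}

The \emph{rigid stabilizer} $\Rist(v)$ consists of the elements of $G$
that fix every vertex outside $T_v$. The product of the groups
$\Rist(v)$ over the $n$th level is direct, and is denoted $\Rist(n)$.
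The group $G$ is \emph{weakly branch} if all $\Rist(n)$ are non-trivial,
and \emph{branch} if they all have finite index. An infinite group is
\emph{just-infinite} if all its proper quotients are finite.

The next fact is the double commutator lemma for level-transitive
groups, see the proof of~\cite[Theorem~4]{grigorchuk}.

\begin{lemma}
\label{l:double}
Every non-trivial normal subgroup of $G$ contains the commutator
subgroup of $\Rist(n)$ for some $n$.
\end{lemma}

The class of virtually solvable groups is closed under extensions. We
will also use the following theorem of J.~Groves~\cite{groves}, see
also~\cite{breuillard}. Here $\Aff(\Bbbk)$ is the group of the maps
$x\mapsto ax+b$, $a\ne 0$, of a field $\Bbbk$.

\begin{theorem}
\label{th:groves}
If a finitely generated solvable group is not virtually nilpotent, then
some subgroup of finite index has a homomorphism to $\Aff(\Bbbk)$, for
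some field $\Bbbk$, whose image is not virtually nilpotent.
\end{theorem}

\subsection{Symmetries of the Julia set}

Let $\mu$ be the measure of maximal entropy of $f$. Its support is $J$,
it satisfies $f^*\mu=d\cdot\mu$, and it has continuous local potentials.
The following is a case of G.~Levin's theorem~\cite{levin}. It relies on
the assumption that $f$ is not exceptional.

\begin{theorem}
\label{th:levin}
Let $B$ be a disc centered at a point of $J$. Consider a family of
holomorphic maps $\sigma:B\arr\CS$ such that $\sigma^{-1}(J)=J\cap B$
and $\sigma^*\mu=\mu|_B$. If the family is normal and has no constant
limit functions, then it is finite.
\end{theorem}

\subsection{Weak Lefschetz theorem}

We need the two-dimensional case of part~A of the Weak Lefschetz Theorem
of M.~Nori~\cite{nori}.

\begin{theorem}
\label{th:nori}
Let $q:U\arr X$ be a locally biholomorphic map from a connected complex
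surface to a smooth connected projective surface. Suppose that $U$
contains an irreducible compact curve $H$, possibly singular, with
$H^2>0$. Then for every proper algebraic subset $R\subset X$ the image
of $\pi_1(U\setminus q^{-1}(R))$ in $\pi_1(X\setminus R)$ has finite
index.
\end{theorem}

We denote by $g(C)$ the genus of a curve, and by $\omega_X$ the
canonical class of $X$.

\begin{corollary}
\label{cor:nori}
Let $h:C\arr X$ be the normalization of an irreducible curve in $X$, and
let $R\subset X$ be a curve, possibly empty. Suppose that $Z=h^{-1}(R)$
is finite, and that at each point of $Z$ the map $h$ is an immersion
transversal to $R$ at a smooth point of $R$. If
$2g(C)-2>\deg h^*\omega_X$, then the image of $\pi_1(C\setminus Z)$ in
$\pi_1(X\setminus R)$ has finite index.
\end{corollary}

\begin{proof}
We use a tubular neighborhood, as in~\cite{nori}. Take a separate thin
neighborhood of every local branch of $h(C)$ at each singular point, and
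paste these to a thin neighborhood of the rest of the curve. We get a
locally biholomorphic map $q:U\arr X$ and a curve $H\subset U$ whose
normalization $C\arr H$ is a homeomorphism. By the adjunction formula,
\[H^2=2p_a(H)-2-\deg h^*\omega_X\ge 2g(C)-2-\deg h^*\omega_X>0.\]
By transversality, we can shrink $U$ so that $U\setminus q^{-1}(R)$
deformation retracts onto $H\setminus q^{-1}(R)\approx C\setminus Z$.
Now apply Theorem~\ref{th:nori}.
\end{proof}

\subsection{Weights}

For a finitely generated group $\Delta$ and $c\ge 1$, let
$\mm_c(\Delta)$ be the complexified Malcev Lie algebra of
$\Delta/\gamma_{c+1}(\Delta)$, where $\gamma_i$ are the terms of the
lower central series. It is spanned by the elements $\log g$, for
$g\in\Delta$, and its abelianization is $\mm_1(\Delta)=H_1(\Delta,\C)$.
Passage to the Malcev Lie algebra is an exact functor on finitely
generated nilpotent groups. A homomorphism whose image has finite index
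induces a surjection of the algebras $\mm_c$.

\begin{theorem}
\label{th:weights}
For smooth connected complex algebraic curves $Y$ with base-points, the
Lie algebras $\mm_c(\pi_1(Y))$ have gradings by positive integers with
the following properties.
\begin{itemize}
\item[(i)] They are preserved by the homomorphisms induced by pointed
morphisms of curves, and by the projections $\mm_{c'}\arr\mm_c$ for
$c'\ge c$.
\item[(ii)] Only the degrees $1$ and $2$ occur in $H_1(Y,\C)$. The part
of degree $2$ is spanned by the loops around the punctures of $Y$.
\end{itemize}
\end{theorem}

The gradings come from the mixed Hodge structure of J.~Morgan and
R.~Hain~\cite{morgan,hain}. One applies Deligne's splitting of the
weight filtration, which is functorial and compatible with tensor
products (see~\cite[Chapter~3]{ps}), and changes the signs of the
weights.

\section{Preimages of the diagonal}
\label{s:diagonal}

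\subsection{The genus}

The $n$th preimage of the diagonal under $f\times f$ is the curve
$f^n(x)=f^n(y)$ in $\CS\times\CS$. These curves increase with $n$. The
\emph{depth} of an irreducible component is the first $n$ for which it
appears. We will denote by $C$ the normalization of a component, and by
$\alpha,\beta:C\arr\CS$ its projections. Since
$f^n\circ\alpha=f^n\circ\beta$, they have the same degree $D(C)$.

\begin{proposition}
\label{pr:genus}
For every $A>0$, only finitely many components of the iterated preimages
of the diagonal satisfy $2g(C)-2\le A\cdot D(C)$.
\end{proposition}

\begin{proof}
Fix $N\ge 2A+6$ disjoint discs $B_1,\ldots,B_N$ centered at points of
$J$. Normalize the spherical area so that $\CS$ has area $1$.

Let $C$ satisfy the inequality, and put $D=D(C)$. By the
Riemann--Hurwitz formula, $\alpha$ has at most $(A+2)D$ critical points,
counted with multiplicity. A component of $\alpha^{-1}(B_i)$ of degree
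$k\ge 2$ over $B_i$ contains at least $k-1\ge k/2$ of them. Consequently,
the sets $\alpha^{-1}(B_i)$ together have at least $ND-2(A+2)D\ge 2D$
components of degree one. The sum of the areas of their images under
$\beta$ is at most $D$. Hence there is a single-valued branch
\[\sigma_C=\beta\circ\alpha^{-1}:B_i\arr\CS\]
whose image has area at most $1/2$. Its graph determines $C$.

Suppose that there are infinitely many such curves. Then infinitely many
maps $\sigma_C$ are defined on the same disc $B$. Each of them omits
three points whose mutual distances are bounded below by an absolute
constant. So they form a normal family. The equality
$f^n\circ\sigma_C=f^n$ implies that $\sigma_C^{-1}(J)=J\cap B$ and
$\sigma_C^*\mu=\mu|_B$.

Suppose that a sequence of these maps converges to a constant. Their
compositions with a continuous local potential of $\mu$ also converge to
a constant, locally uniformly. Then $\sigma_C^*\mu\arr 0$, which is
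impossible, as $\mu(B)>0$. The family thus contradicts
Theorem~\ref{th:levin}.
\end{proof}

\subsection{Pairs of sections}

For two vertices $u,v$ of the same level of $T_t$, let $\delta(u,v)$ be
the smallest $k$ such that $f^k(u)=f^k(v)$.

\begin{theorem}
\label{th:pairs}
There exists $m$ such that, whenever $\delta(u,v)>m$, the image of
\[(\phi_u,\phi_v):\St(u)\cap\St(v)\arr\Pi_u\times\Pi_v\]
has finite index. In particular, its image in $G_u\times G_v$ has finite
index.
\end{theorem}

\begin{proof}
By Proposition~\ref{pr:genus}, we can choose $m$ so that every component
of depth greater than $m$ satisfies
\begin{equation}
\label{eq:genus}
2g(C)-2>2(|P|-2)\,D(C).
\end{equation}
Let $u,v\in f^{-n}(t)$ and $\delta(u,v)>m$. The curve $f^n(x)=f^n(y)$ is
smooth at $(u,v)$, and its component through this point has depth
$\delta(u,v)$. Let $C$ be its normalization. The branched covering
$f^n\circ\alpha:C\arr\CS$ corresponds to the subgroup
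$\St(u)\cap\St(v)$, and $\phi_u$, $\phi_v$ are induced by $\alpha$,
$\beta$.

Let $E$ be the image of $(\phi_u,\phi_v)$. Its projections
$A_1\le\Pi_u$ and $A_2\le\Pi_v$ have finite index. By Goursat's lemma,
there are epimorphisms $q_i:A_i\arr Q$ such that
\[E=\{(a_1,a_2)\in A_1\times A_2\;:\;q_1(a_1)=q_2(a_2)\}.\]
We have to show that $Q$ is finite. Suppose that it is not.

\emph{Step 1: a finite covering.} Choose a finite Galois covering
$\eta:S\arr\CS$, branched only over $P$, whose subgroups in $\Pi_u$ and
$\Pi_v$ are contained in $A_1$ and $A_2$. Each $A_i$ has only finitely
many conjugacy classes of maximal cyclic peripheral subgroups. Hence, if
the ramification indices of $\eta$ are sufficiently divisible, then the
image under $q_i$ of a small loop around a point of $\eta^{-1}(P)$ is
either trivial or of infinite order. Let $R_i\subseteq\eta^{-1}(P)$ be
the set of points for which the order is infinite. We get homomorphisms
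\[q_i:\pi_1(S\setminus R_i)\arr Q\]
with infinite images. The base-points are chosen above $u$ and $v$.

Let $C'$ be the normalization of the component of the preimage of our
curve in $S\times S$ that passes through the pair of base-points. Denote
its projections by $\alpha',\beta'$. We have
$q_1\alpha'_*=q_2\beta'_*$ on the fundamental group of $C'$ minus a
finite set. Applying this to small loops in $C'$, we see that
$(\alpha')^{-1}(R_1)=(\beta')^{-1}(R_2)$. Denote this set by $Z$. The
image of
\begin{equation}
\label{eq:image}
\pi_1(C'\setminus Z)\arr\pi_1(S\setminus R_1)\times\pi_1(S\setminus R_2)
\end{equation}
is contained in the subgroup $\{q_1(a_1)=q_2(a_2)\}$, so it has infinite
index.

\emph{Step 2: blowing up.} Put $R=(R_1\times S)\cup(S\times R_2)$. By
Step~1, the curve $C'$ meets $R$ only at nodes of $R$. It satisfies the
equation $f^n(\eta(x))=f^n(\eta(y))$. Near a node this equation becomes
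$x^k=y^l$ in suitable local coordinates on the two factors, and $R$
becomes $xy=0$. Hence every branch of $C'$ at a node has the form
$s\mapsto(s^a,\zeta s^b)$, where $a,b$ are coprime and $\zeta\ne 0$.

Blowing up the node replaces $(a,b)$, for $a\ge b$, by $(a-b,b)$. So,
after finitely many blow-ups at nodes of the reduced total transform of
$R$, all these branches are smooth and transversal to it at smooth
points. Let $X$ be the resulting surface, $R_X$ the reduced total
transform, and $h:C'\arr X$ the lifted map. We have
$X\setminus R_X=(S\times S)\setminus R$ and $h^{-1}(R_X)=Z$.

\emph{Step 3: degrees.} Since we blew up only nodes, $\omega_X+R_X$ is
the pull-back of $\omega_{S\times S}+R$. Therefore
\[\deg h^*\omega_X\le\deg\alpha'\cdot(2g(S)-2+|R_1|)+
\deg\beta'\cdot(2g(S)-2+|R_2|).\]
By the Riemann--Hurwitz formula,
$2g(S)-2+|R_i|\le(|P|-2)\deg\eta$. Let $e$ be the degree of $C'\arr C$.
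Then $\deg\alpha'\cdot\deg\eta=\deg\beta'\cdot\deg\eta=eD(C)$.
Using~\eqref{eq:genus}, we get
\[\deg h^*\omega_X\le 2e(|P|-2)D(C)<e(2g(C)-2)\le 2g(C')-2.\]
By Corollary~\ref{cor:nori}, the image of~\eqref{eq:image} has finite
index, which is a contradiction.
\end{proof}

\section{Rigid stabilizers and quotients}
\label{s:rist}

All stabilizers in this section are taken in $G$, and $m$ is as in
Theorem~\ref{th:pairs}. We use the theorem in the following form. Let
$\Gamma$ be a subgroup of finite index in $G$ that fixes $u$ and $v$,
and let $L_u,L_v$ be the kernels of $\phi_u,\phi_v$ in $\Gamma$. Then
\begin{equation}
\label{eq:kernels}
\delta(u,v)>m\quad\Longrightarrow\quad[\Gamma:L_uL_v]<\infty.
\end{equation}
Indeed, the image of $\Gamma$ has finite index in $G_u\times G_v$, so
$\phi_u(L_v)$ has finite index in $G_u$.

\subsection{Solvable quotients}

\begin{proposition}
\label{pr:solvable}
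Every virtually solvable quotient of $G$ is virtually nilpotent. The
group $G$ is not virtually solvable.
\end{proposition}

\begin{proof}
Suppose that the first statement is false. By Theorem~\ref{th:groves},
there is a subgroup $H\le G$ of finite index and a homomorphism
$\rho:H\arr\Aff(\Bbbk)$ whose image is not virtually abelian. Its linear
part $\lambda:H\arr\Bbbk^\times$ has infinite image. The image under
$\rho$ of every subgroup of finite index contains a non-trivial
translation.

Fix $n$, put $\Gamma=H\cap\St(n)$, and let $V$ be the set of vertices
$v$ of the $n$th level such that $\lambda(L_v)$ is trivial. Let us show
that $V$ is non-empty. Otherwise, list the vertices of the level as
$v_1,v_2,\ldots$ and choose $h_i\in L_{v_i}$ with $\lambda(h_i)\ne 1$.
Choose $g_0\in\Gamma$ such that $\rho(g_0)$ is a non-trivial
translation, and put $g_i=[g_{i-1},h_i]$. Then every $\rho(g_i)$ is a
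non-trivial translation, and $g_i\in L_{v_1}\cap\cdots\cap L_{v_i}$.
This is impossible, since the intersection of all $L_{v_i}$ is trivial.

The set $V$ is $H$-invariant, so $|V|\ge d^n/[G:H]$. For large $n$ this
is greater than $d^m$, and then $V$ contains vertices $u,v$ with
$\delta(u,v)>m$. By~\eqref{eq:kernels}, the image of $\lambda$ is
finite, a contradiction.

If $G$ were virtually solvable, it would therefore be virtually
nilpotent, of some Hirsch length $r>0$. But a subgroup of $G$ maps onto
a subgroup of finite index in $G\times G$, which gives $r\ge 2r$.
\end{proof}

\subsection{Rigid stabilizers}

Let us call normal subgroups $M,N$ of a group $\Gamma$ \emph{coprime} if
$\Gamma/MN$ is virtually solvable.

\begin{lemma}
\label{l:coprime}
If $M$ is coprime with $N_1$ and with $N_2$, then it is coprime with
$N_1\cap N_2$.
\end{lemma}

\begin{proof}
The quotient of $\Gamma$ by $N=MN_1\cap MN_2$ is virtually solvable, and
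$[N,N]\le M[N_1,N_2]\le M(N_1\cap N_2)$.
\end{proof}

\begin{theorem}
\label{th:weak}
Let $f$ be a non-exceptional post-critically finite rational function.
Then $\img{f}$ is weakly branch, and every proper quotient of $\img{f}$
is virtually nilpotent.
\end{theorem}

\begin{proof}
Fix $n\ge 1$ and put $\Gamma=\St(n+m)$. For a vertex $u$ of the $n$th
level, $L_u$ is the intersection of the groups $L_{u'}$ over the
descendants $u'$ of $u$ on the level $n+m$. If $u'$ and $v'$ descend
from different vertices $u$ and $v$ of the $n$th level, then
$\delta(u',v')>m$. So $L_{u'}$ and $L_{v'}$ are coprime,
by~\eqref{eq:kernels}. Applying Lemma~\ref{l:coprime} repeatedly, we
conclude that $L_u$ is coprime with
\[\bigcap_{v\ne u}L_v=\Gamma\cap\Rist(u).\]

Put $R_u=\phi_u(\Rist(u))$. It is a normal subgroup of $G_u$, and
$\phi_u(\Gamma)$ has finite index in $G_u$. It follows that $G_u/R_u$ is
virtually solvable. By Proposition~\ref{pr:solvable}, the group $R_u$ is
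non-trivial. Thus $G$ is weakly branch.

The group $\St(n)/\Rist(n)$ embeds into $\prod_uG_u/R_u$. Hence
$G/\Rist(n)$ is virtually solvable. By Lemma~\ref{l:double}, every
proper quotient of $G$ is virtually solvable, and by
Proposition~\ref{pr:solvable} it is virtually nilpotent.
\end{proof}

\begin{corollary}
\label{cor:normal}
If $N$ is a non-trivial normal subgroup of $G$, then
$N_v=\phi_v(N\cap\Rist(v))$ is a non-trivial normal subgroup of $G_v$
for every vertex $v$.
\end{corollary}

\begin{proof}
It is normal, since $\phi_v$ is onto. If it were trivial, then
$R_v\cong\Rist(v)$ would embed into $G/N$. Both $R_v$ and $G_v/R_v$
would be virtually solvable, contradicting
Proposition~\ref{pr:solvable}.
\end{proof}

\section{Characters}
\label{s:characters}

\begin{defi}
A \emph{character} at $t$ is a homomorphism $\chi:\Lambda\arr(\C,+)$,
where $\Lambda$ has finite index in $\Pi_t$, that vanishes on
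$\Lambda\cap K_t$. Characters that agree on a subgroup of finite index
are identified. They form a vector space $\HH_t$.
\end{defi}

Characters are thus homomorphisms from finite index subgroups of $G_t$
to $\C$. For every $n$ we have a linear map
\[\Sigma_n:\bigoplus_{v\in f^{-n}(t)}\HH_v\arr\HH_t:\quad
(\chi_v)\mapsto\sum_v\chi_v\circ\phi_v.\]
Our aim is to show that it is onto, and to describe the summands for
large $n$.

\subsection{Periodic coverings}

For a subgroup $\Lambda\le\Pi_t$ of finite index, let
$\theta_\Lambda:\widehat Y_\Lambda\arr\CS$ be the corresponding pointed
compact branched covering. Put
\[Y_\Lambda=\widehat Y_\Lambda\setminus\theta_\Lambda^{-1}(P_\infty),
\qquad\Lambda|_v=\phi_v(\Lambda\cap\St(v)).\]
Loops around the points of $P\setminus P_\infty$ have finite order in
$G_t$. Hence every character defined on $\Lambda$ factors through
$\pi_1(Y_\Lambda)$.

A finite connected covering of $\CS$ branched only over $P$ is called
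\emph{periodic} if it is isomorphic to its pull-back by some iterate of
$f$. Base-points are ignored here, and all fiber products are
normalized.

\begin{lemma}
\label{l:periodic}
Let $s$ be a positive integer.
\begin{itemize}
\item[(i)] Every periodic covering $\theta$ has genus zero and is a part
of a lift $(F,\theta)$.
\item[(ii)] If $[\Pi_t:\Lambda]\le s$, then for all vertices $v$ of
every sufficiently deep level the covering $\theta_{\Lambda|_v}$ is
periodic, of degree at most $s$.
\item[(iii)] There is a periodic Galois covering that factors through
all periodic coverings of degree at most $s$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) An isomorphism of $\theta:Y\arr\CS$ with its pull-back by $f^k$
gives a map $F:Y\arr Y$ of degree $d^k$ such that
$\theta\circ F=f^k\circ\theta$ and $(\theta,F)$ is generically
injective. Hence $Y$ is a sphere or a torus. It is not a torus, since
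$f$ is not exceptional.

(ii) For $x\in f^{-1}(t)$ we have
\[[\Pi_x:\Lambda|_x]\le[\St(x):\Lambda\cap\St(x)]\le[\Pi_t:\Lambda].\]
Both inequalities are equalities exactly when the pull-back of
$\theta_\Lambda$ by $f$ is connected and branched only over $P$. In this
case the pull-back is $\theta_{\Lambda|_x}$.

Let $\theta_0,\theta_1,\ldots,\theta_n$ be the coverings obtained along
the path from the root to $v$. There are finitely many coverings of
degree at most $s$ branched only over $P$. If $n$ is greater than their
number, then $\theta_i\cong\theta_j$ for some $i<j$. The degrees are
constant between $i$ and $j$, so each of
$\theta_{i+1},\ldots,\theta_j$ is the pull-back of the previous one. From
then on the sequence repeats this cycle, hence $\theta_n$ is periodic.

(iii) Let $W$ be the fiber product of $s$ copies of each periodic
covering of degree at most $s$. It is isomorphic to its pull-back by
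some $f^k$. Counting components, we see that the pull-back of each
component is connected. So pull-back by $f^k$ permutes the components,
and all of them are periodic. Take the component containing a point
above $t$ whose coordinates list all points of the fibers of the given
coverings. It corresponds to the intersection of the kernels of their
monodromy actions, so it is Galois.
\end{proof}

\begin{lemma}
\label{l:units}
Let $(F,\theta)$ be a lift of $f^k$, let $\theta(y)=t\notin P$, and let
$\Lambda\le\Pi_t$ be the stabilizer of $y$. For a unit $u$ of $F$ and
$g\in\Lambda$, let $\chi^u(g)$ be the winding number of $u$ along the
lift of $g$ by $\theta$ starting at $y$. Then $\chi^u$ is a character.
It is non-zero if $u$ is not constant.
\end{lemma}

\begin{proof}
The second statement is clear. Let $g\in\Lambda\cap K_t$, and let
$\widetilde g$ be its lift by $\theta$. For large $n$, all lifts of $g$
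by $f^{kn}$ are closed and lie in small discs. By Lemma~\ref{l:lifts},
all lifts of $\widetilde g$ by $F^n$ are also closed. Each of them lies
in a component of the $\theta$-preimage of a small disc. Such a
component is a disc disjoint from $P_\infty(F)$.

Since $F$ permutes $P_\infty(F)$, there is a unit $u_n$ whose divisor is
mapped by $F^n$ to the divisor of $u$. Then $u(z)$ is a constant
multiple of $\prod_{F^n(z')=z}u_n(z')$. Thus $\chi^u(g)$ is the sum of
the winding numbers of $u_n$ along the lifts of $\widetilde g$, and they
are all zero.
\end{proof}

\subsection{Nilpotent quotients and their weights}

For a subgroup $\Lambda\le\Pi_t$ of finite index, put
\[\gl_c(\Lambda)=\mm_c(\pi_1(Y_\Lambda)),\qquad
\hl_c(\Lambda)=\mm_c(\ov\Lambda).\]
The algebra $\gl_c(\Lambda)$ is graded by Theorem~\ref{th:weights}. The
kernel of $\Lambda\arr\pi_1(Y_\Lambda)$ is generated by elements of
finite order in $G_t$. We therefore have a natural epimorphism
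$\gl_c(\Lambda)\arr\hl_c(\Lambda)$. Its kernel is spanned by the
elements $\log g$ for $g\in\Lambda\cap K_t$.

Inclusions of subgroups are induced by pointed morphisms of the curves
$Y_\Lambda$. The same is true for the homomorphisms
$\phi_v:\Lambda'\arr\Lambda_v$, where $\Lambda'\le\St(v)$ and
$\Lambda_v\le\Pi_v$, because $f(P_\infty)\subseteq P_\infty$. Hence all
these homomorphisms induce graded maps of the algebras $\gl_c$.

The next lemma says that a nilpotent quotient can be computed from
nilpotent quotients of the sections.

\begin{lemma}
\label{l:factor}
Let $\Lambda$, $c$, and $n$ be given. There exist $c'\ge c$ and
subgroups $\Lambda_v\le\Pi_v$ of finite index, for $v\in f^{-n}(t)$,
with the following property. Put
\[\Lambda'=\{g\in\Lambda\cap\St(n)\;:\;\phi_v(g)\in\Lambda_v
\text{ for all }v\}.\]
Then the kernel of the map
$\gl_{c'}(\Lambda')\arr\bigoplus_v\hl_{c'}(\Lambda_v)$ is contained in
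the kernel of the map $\gl_{c'}(\Lambda')\arr\hl_c(\Lambda)$.
\end{lemma}

\begin{proof}
Let $H\le\ov\Lambda$ be a normal subgroup of finite index in $G$, and
put $N=\gamma_{c+1}(H)$. It is a non-trivial normal subgroup of $G$. By
Corollary~\ref{cor:normal} and Theorem~\ref{th:weak}, the groups
$G_v/N_v$ are virtually nilpotent. Choose $c'\ge c$ and $\Lambda_v$ so
that $\gamma_{c'+1}(\ov{\Lambda_v})\le N_v$.

Suppose that $g\in\Lambda'$ has trivial image in
$\prod_v\ov{\Lambda_v}/\gamma_{c'+1}(\ov{\Lambda_v})$. Then its image in
$G$ is a product of elements of the groups $N\cap\Rist(v)$, hence it
belongs to $N\le\gamma_{c+1}(\ov\Lambda)$. So the homomorphism
$\Lambda'\arr\ov\Lambda/\gamma_{c+1}(\ov\Lambda)$ factors through the
image of $\Lambda'$ in this product. It remains to pass to Malcev Lie
algebras.
\end{proof}

\begin{proposition}
\label{pr:graded}
The kernel of $\gl_c(\Lambda)\arr\hl_c(\Lambda)$ is a graded ideal.
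\end{proposition}

\begin{proof}
Let $g\in\Lambda\cap K_t$. We have to show that the homogeneous
components of $\log g$ vanish in $\hl_c(\Lambda)$. By
Lemma~\ref{l:small}, there is $n$ such that all lifts of $g$ by $f^n$
are loops in small discs. Apply Lemma~\ref{l:factor} with this $n$, and
take $k\ge 1$ such that $g^k\in\Lambda'$.

The preimage of a small disc in $\widehat Y_{\Lambda_v}$ is a union of
discs contained in $Y_{\Lambda_v}$. Hence $\phi_v(g^k)$ is trivial in
$\pi_1(Y_{\Lambda_v})$. Thus $\log g^k$ belongs to the kernel of the
graded map
\[\gl_{c'}(\Lambda')\arr\bigoplus_v\gl_{c'}(\Lambda_v),\]
and so do its homogeneous components. By Lemma~\ref{l:factor}, these
components vanish in $\hl_c(\Lambda)$. Their images in $\gl_c(\Lambda)$
are the homogeneous components of $k\log g$.
\end{proof}

The algebras $\hl_c(\Lambda)$ are therefore graded, and so are the
natural maps between them. The characters defined on $\Lambda$ are the
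linear functionals on $\hl_1(\Lambda)$. We say that a character has
\emph{degree} $j\in\{1,2\}$ if it vanishes on the component of the other
degree. This does not depend on the choice of $\Lambda$. By
Theorem~\ref{th:weights}, a character has degree $1$ if and only if it
vanishes on all peripheral elements of its domain.

\subsection{Decomposition of characters}

\begin{lemma}
\label{l:lowest}
Let $j\in\{1,2\}$. Suppose that, for all base-points and all $\Lambda$,
no degree less than $j$ occurs in $\hl_1(\Lambda)$. Then for every $n$,
each character of degree $j$ is equal to $\Sigma_n((\chi_v))$ for some
characters $\chi_v$ of degree $j$.
\end{lemma}

\begin{proof}
Let $\chi$ be defined on $\Lambda$. Apply Lemma~\ref{l:factor} with
$c=1$. Put $\mathfrak{n}=\bigoplus_v\hl_{c'}(\Lambda_v)$, and let
$\mathfrak{s}$ be the image of $\gl_{c'}(\Lambda')$ in $\mathfrak{n}$.
It is a graded subalgebra, and $\chi$ defines a functional on
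$\mathfrak{s}$ supported in degree $j$. Extend it to a functional on
$\mathfrak{n}$ supported in degree $j$.

The nilpotent algebra $\mathfrak{n}$ is generated by any graded
complement of $[\mathfrak{n},\mathfrak{n}]$, hence by elements of degree
at least $j$. So $[\mathfrak{n},\mathfrak{n}]$ lies in degrees at least
$2j>j$, and the extended functional vanishes on it. Consequently, it is
a sum of functionals of degree $j$ on the spaces $\hl_1(\Lambda_v)$.
\end{proof}

\begin{lemma}
\label{l:average}
Suppose that $\chi=\Sigma_n((\chi_v))$ is defined on $\Lambda$. Then the
characters $\chi_v$ can be chosen so that $\chi_v$ is defined on
$\Lambda|_v$. If the original $\chi_v$ have degree $1$, then so do the
new ones.
\end{lemma}

\begin{proof}
The group $\Pi_t$ acts on $\HH_t$ by conjugation. It also acts on
$\bigoplus_v\HH_v$: the lift of a loop $g$ starting at $v$ identifies
$\HH_v$ with $\HH_{g(v)}$. These identifications preserve the property
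of vanishing on peripheral elements. All orbits are finite, and
$\Sigma_n$ is equivariant.

The character $\chi$ is fixed by $\Lambda$. So we can replace $(\chi_v)$
by the average of its $\Lambda$-orbit. Then $\chi_v$ is fixed by
$\Lambda|_v$. It extends to $\Lambda|_v$, because
$H^1(\Delta,\C)=H^1(\Delta_0,\C)^\Delta$ for every normal subgroup
$\Delta_0$ of finite index in a group $\Delta$. The extension vanishes
on $\Lambda|_v\cap K_v$, since $\C$ is torsion-free.
\end{proof}

\begin{theorem}
\label{th:characters}
Let $\chi$ be a character defined on a subgroup of index at most $s$.
For all large $n$ we have $\chi=\Sigma_n((\chi_v))$, where each $\chi_v$
is defined on a subgroup of $\Pi_v$ whose covering is periodic, of
degree at most $s$.
\end{theorem}

\begin{proof}
Suppose first that $\chi$ has degree $1$ and is defined on $\Lambda$.
The assumption of Lemma~\ref{l:lowest} is empty for $j=1$. By that lemma
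and Lemma~\ref{l:average}, we have $\chi=\Sigma_n((\chi_v))$, where
$\chi_v$ is defined on $\Lambda|_v$ and vanishes on peripheral elements.
For large $n$ the coverings $\theta_{\Lambda|_v}$ have genus zero, by
Lemma~\ref{l:periodic}. Then $\Lambda|_v$ is generated by peripheral
elements, and $\chi=0$.

Consequently, all spaces $\hl_1(\Lambda)$ are concentrated in degree
$2$. Now Lemma~\ref{l:lowest} applies with $j=2$ to every character, and
the theorem follows from Lemmas~\ref{l:average} and~\ref{l:periodic}.
\end{proof}

\section{Just-infinite groups and branch groups}
\label{s:criteria}

\begin{theorem}
\label{th:ji}
Let $f$ be a non-exceptional post-critically finite rational function.
Then $\img{f}$ is just-infinite if and only if every lift has at most
one superattracting periodic point. In this case $\img{f}$ is branch.
\end{theorem}

\begin{proof}
Let us show that $G$ is just-infinite if and only if $\HH_t=0$. An
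infinite proper quotient is virtually nilpotent by
Theorem~\ref{th:weak}, so it provides a non-zero character. Conversely,
if there is a non-zero character, then some normal subgroup $H$ of
finite index has infinite abelianization. The quotient $G/[H,H]$ is
infinite, and it is proper by Proposition~\ref{pr:solvable}.

If a lift has two superattracting periodic points, then it has a
non-constant unit, and $\HH_t\ne 0$ by Lemma~\ref{l:units}. Suppose now
that $\HH_t\ne 0$. By Theorem~\ref{th:characters}, there is a non-zero
character defined on the subgroup of a periodic covering $\theta$. Let
$(F,\theta)$ be the corresponding lift. The character factors through
the fundamental group of
$\CS\setminus\theta^{-1}(P_\infty)=\CS\setminus P_\infty(F)$. Hence
$|P_\infty(F)|\ge 2$.

The last statement holds because the groups $\Rist(n)$ are non-trivial
and normal.
\end{proof}

\begin{theorem}
\label{th:branch}
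Let $f$ be a non-exceptional post-critically finite rational function.
Then $\img{f}$ is branch if and only if no lift has a multiplicative
relation.
\end{theorem}

\begin{proof}
We first show that $G$ is branch if and only if all the maps $\Sigma_n$
are injective. Consider $\St(n)\le G$ as a subgroup of $\prod_vG_v$. Its
projections to the factors have finite index, and its intersections with
the factors are the groups $R_v$. It follows that $\Rist(n)=\prod_vR_v$
has finite index in $G$ if and only if $\St(n)$ has finite index in
$\prod_vG_v$. If this is so, then $\Sigma_n$ is injective.

Suppose that the index is infinite. By Theorem~\ref{th:weak}, there are
subgroups $H_v\ge R_v$ of finite index in $G_v$ such that $H_v/R_v$ are
nilpotent. The image of $\St(n)\cap\prod_vH_v$ has infinite index in
$\prod_vH_v/R_v$. A subgroup of infinite index in a finitely generated
nilpotent group lies in the kernel of a non-zero homomorphism to $\Z$.
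This homomorphism is a non-zero element of the kernel of $\Sigma_n$.

Suppose that a lift $(F,\theta)$ of $f^k$ has a multiplicative relation
$\prod_iu_i(y_i(y))\equiv 1$ between the branches of $F^{-n}$. Put
$t=\theta(y)$ for a generic $y$. By Lemma~\ref{l:lifts}, the points
$\theta(y_i(y))$ are the distinct vertices of the level $kn$ of $T_t$.
The characters $\chi^{u_i}$ at these vertices, given by
Lemma~\ref{l:units}, form a non-zero element of the kernel of
$\Sigma_{kn}$. So $G$ is not branch.

Conversely, let $(\chi_v)$ be a non-zero element of the kernel of some
$\Sigma_r$. Let $s$ bound the indices of the domains of the $\chi_v$.
Let $\theta$ be the Galois covering from Lemma~\ref{l:periodic}(iii),
and let $(F,\theta)$ be the corresponding lift of some $f^k$. Apply
Theorem~\ref{th:characters} to each $\chi_v$. For large $n$ we get a
non-zero element $(\chi_w)$ of the kernel of $\Sigma_{kn}$ such that
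every $\chi_w$ is defined on the normal subgroup of $\Pi_w$
corresponding to $\theta$.

Choose $y\in\theta^{-1}(t)$, and let $y_w$ be the branch of $F^{-n}$
near $y$ such that $\theta(y_w(y))=w$. Using $y_w(y)$ as the base-point,
we regard $\chi_w$ as an element of $H^1(Y,\C)$, where
$Y=\CS\setminus P_\infty(F)$. Let $W$ be the Galois closure of the
covering $F^n$, so that all $y_w$ are meromorphic functions on $W$. Let
$W^\circ$ be the part of $W$ lying above $Y$. The equality
$\Sigma_{kn}((\chi_w))=0$ means that $(\chi_w)$ belongs to the kernel of
\[\sum_wy_w^*:\bigoplus_wH^1(Y,\C)\arr H^1(W^\circ,\C).\]

This map is defined over $\Z$, so its kernel contains a non-zero
integral element. Integral classes on $Y$ are winding numbers of units.
We get units $u_w$, not all constant, such that $\prod_wu_w\circ y_w$
has zero winding number along every loop in $W^\circ$. This function has
no zeros or poles on $W$, hence it is constant. Rescaling one of the
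units, we obtain a multiplicative relation.
\end{proof}

\section{Miscellany}

We keep the assumption that $f$ is post-critically finite and not
exceptional.

\subsection{Spheres and dendrites}

By Theorem~\ref{th:ji}, the group $\img{f}$ is never just-infinite when
$|P_\infty|\ge 2$. If $P_\infty$ is empty, then by Lemma~\ref{l:lifts}
no lift has superattracting periodic points. We get the following.

\begin{corollary}
If the Julia set of $f$ is the whole sphere, then $\img{f}$ is a
just-infinite branch group.
\end{corollary}

Lifts other than $f$ matter in Theorem~\ref{th:ji} only when
$|P_\infty|=1$. For polynomials they do not matter at all.

\begin{corollary}
\label{cor:dendrite}
Let $f$ be a polynomial. Then $\img{f}$ is just-infinite if and only if
no finite critical point of $f$ is periodic, i.e., if and only if the
Julia set is a dendrite. In this case $\img{f}$ is branch.
\end{corollary}

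\begin{proof}
If a finite critical point is periodic, then $|P_\infty|\ge 2$. Suppose
that $P_\infty=\{\infty\}$, and let $(F,\theta)$ be a lift. The set
$P_\infty(F)=\theta^{-1}(\infty)$ is finite and completely invariant
under $F$. If it has more than one point, then $F$ is conjugate to a
power map. An iterate of $f$ is then a finite quotient of an affine map
of the cylinder, so $f$ is exceptional.
\end{proof}

\subsection{Groups that are not branch}

\begin{corollary}
Suppose that $f\circ\sigma=f$ for a M\"obius transformation $\sigma$
different from the identity, and that $P_\infty\cap\sigma(P_\infty)$
contains at least two points. Then $\img{f}$ is not branch.
\end{corollary}

\begin{proof}
There is a non-constant unit $u$ whose zeros and poles belong to
$P_\infty\cap\sigma(P_\infty)$. Then $u\circ\sigma$ is also a unit. If
$y_1$ is a branch of $f^{-1}$, then $y_2=\sigma\circ y_1$ is another
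branch, and $u(y_2)/(u\circ\sigma)(y_1)\equiv 1$.
\end{proof}

Together with Corollary~\ref{cor:dendrite}, this shows that the iterated
monodromy group of a non-exceptional post-critically finite polynomial
$z^d+c$ is branch if and only if $0$ is not periodic.

\subsection{The Sierpi\'nski gasket}

The following example shows that lifts cannot be omitted from
Theorem~\ref{th:ji}. Let
\[f(z)=z^2-\frac{16}{27z},\qquad p_j=\frac 43e^{2\pi ij/3}.\]
Then $P=\{\infty,p_0,p_1,p_2\}$ and $P_\infty=\{\infty\}$. The preimage
of $p_1$ consists of the non-critical point $p_2$ and one point of local
degree two. The same holds with $p_1$ and $p_2$ exchanged. Therefore the
double covering branched over $p_1$ and $p_2$ is isomorphic to its
pull-back by $f$. It has two points above $\infty$, so $\img{f}$ is not
just-infinite. This agrees with the result of~\cite{bsz} for the Hanoi
Towers group, whose limit space is the Julia set of this function.

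\end{document}
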